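# Localization of the near critical states of random Dirac fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the π-flux model on the square lattice with real hopping disorder, uniformly distributed in $[-W,W]$. For every $W>0$ we prove that the spectrum is almost surely pure point. At all non-zero energies inside the band the eigenfunctions decay exponentially, and wave packets do not spread. This excludes critical states in a finite energy region around the Dirac point. The proof compares systems with increasingly sparse absorbing ports, which are placed in rare resonant arrangements of the bonds.

---

The low-energy excitations of graphene, of d-wave superconductors and of the π-flux lattice are two-dimensional Dirac fermions. Disorder that respects their sublattice symmetry can leave critical states at zero energy [1,2]. Morita and Hatsugai [3] examined the neighbouring states numerically. They found a Thouless number that falls as a power of the system size, together with critical level statistics. They proposed that these states are nevertheless localized, but could not rule out a finite window of critical energies.

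Later field-theoretical work [4–6] describes the singular behaviour at the band centre. Like the scaling theory [7], it predicts localization elsewhere. The proofs of localization for two-dimensional random hopping that we know cover only special regimes, such as band edges [8]. For uniformly distributed *site* disorder, a recent preprint of OpenAI [9] obtains pure point spectrum at every strength. It does not treat bond disorder, and it does not assert exponential decay or dynamical localization.

Here we prove the proposal of Ref. [3] for every strength of the randomness. The Hamiltonian on $\ell^2(\mathbb Z^2)$ is
$$(H\psi)(x)=\sum_{y\sim x}t_{xy}\psi(y),\qquad t_{xy}=t^0_{xy}+W\omega_{xy}.$$
The clean hopping $t^0$ is $(-1)^{x_2}$ on horizontal bonds and $1$ on vertical bonds. The variables $\omega_{xy}=\omega_{yx}$ are independent and uniform on $(-1,1)$. Let $E_*$ be the almost sure value of $\|H\|$.

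**Theorem.** *Let $W>0$. Almost surely $H$ has pure point spectrum, and every eigenfunction with $0<|E|<E_*$ decays exponentially. For every compact $I\subset(-E_*,E_*)\setminus\{0\}$ and every $p>0$,*
$$\mathbb E\,\sup_t\big\||x|^p e^{-itH}1_I(H)e_0\big\|^2<\infty .$$

The strategy is that of Ref. [9]. From it we take:

- the scattering energy and the port-closing identity;
- resonant cells embedded in the true ensemble, their thinning with the help of parent cells, and screening;
- the combination of adaptive data, logarithmic capacity, weak probes and subharmonicity.

No result of Ref. [9] is assumed. The cells and their estimates must be built from bonds alone, which we do by a reflection construction. A recursion over annuli then gives the decay needed for exponential localization.

Besides Menger's theorem, we use two published results.

(A) [10, Lemma 3.1] If $\operatorname{Im}D\le0$, the set of real $s$ with $\|U(D+s)^{-1}V\|_{HS}>t$ has measure at most $C\|U\|_{HS}\|V\|_{HS}/t$, where $C$ is universal.

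(B) [11, in lattice form] Let $H_L$ be the restriction of $H$ to a square of side $L$. Suppose that $\mathbb P(\operatorname{dist}(E',\operatorname{spec}H_L)\le\epsilon)\le C\epsilon L^4$ for $E'$ near $E$. Suppose also that the block of $(H_L-E)^{-1}$ from the central third to the boundary has norm at most $L^{-5}$, with probability tending to one. Then the conclusions of the Theorem hold in a neighbourhood of $E$.

By the sublattice symmetry we may fix $0<E<E_*$. Constants $C,c$ depend only on $E$ and $W$. We write $B_R=[-R,R)^2$.

Let us begin by turning bond disorder into diagonal disorder. Take further independent uniform variables $\omega_x\in(-1,1)$, put $\lambda_x=2+\omega_x$, and define
$$A=\lambda(H-E)\lambda,\qquad A_{xy}=\lambda_x\lambda_yt_{xy},\quad A_{xx}=-E\lambda_x^2 .$$
Since $E\ne0$, the diagonal and bond entries of $A$ in any finite region have a joint density. This fails at the band centre.

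To smooth the edges of the box distribution, we independently *mark* each site or bond variable $\omega_i$ with probability $\vartheta(\omega_i)=\exp[-\epsilon_0/(1-\omega_i^2)]$. Here $\epsilon_0$ is a small constant. A site is *soft* if it and its four bonds are marked.

**Lemma 1.** *Let $M$ project onto the soft sites of $Z=B_{jR}\setminus B_{iR}$, with integers $1\le i<j\le4$ and $R$ large. Let $F\in[0,1]$ be a function of $A$ in a finite region, of the marks, and of further independent variables.*

*(a) Except with probability $Ce^{-cR}$, there is $\chi\in[0,1]$, equal to 1 inside $Z$ and 0 outside, with $[A,\chi]=M[A,\chi]M$ and $\|[A,\chi]\|\le C/R$.*

*(b) $\mathbb EF(A)\le C\int_{-1}^1\mathbb EF(A+sM/R)\,ds+O(R^{-\infty})$.*

*(c) For each $s_0$ there is an event $\Omega$ of probability at least $7/8$ such that $\mathbb E[1_\Omega F(A+sM/R)]\le C(s_0)\,\mathbb EF(A)$ for $|s|\le s_0$.*

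*Proof.* For small $\epsilon_0$, a Peierls estimate shows that, with the stated probability, every path across $Z$ has at least $R/4$ bonds joining two soft sites of $Z$. Take for $1-\chi$ the least number of such bonds on a path from the inside, divided by $R/4$ and truncated at 1.

Now condition on the marks, and let $\rho(s)$ be the density of $A$ evaluated at $A+sM/R$. The shift moves $O(R^2)$ variables, all marked, at speed $O(1/R)$. Up to a smooth Jacobian they enter $\rho$ through $\prod\vartheta(\omega_i)$. Hence
$$|(\log\rho)''|\le CR^{-2}\sum_i(1-\omega_i^2)^{-3}.$$
At $s=0$ the summands are independent and have all moments. Except with probability $O(R^{-\infty})$, the sum is at most $CR^2$ and every $1-\omega_i^2\ge R^{-1/2}$. Then $|(\log\rho)''|\le C$ on $|s|\le s_0$. Thus $\rho(s)+\rho(-s)\ge c\rho(0)$ for $|s|\le1$, which gives (b).

Also $\mathbb E[(\log\rho)'(0)^2]=-\mathbb E(\log\rho)''(0)\le C$. So with probability at least $7/8$ we have $\rho(0)\le C(s_0)\rho(s)$ for all $|s|\le s_0$, which gives (c). ∎

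Next we introduce ports in a finite domain. A port $a$ of strength $\sigma_a\le1$ at the site $x_a$ is a column $y_a=\sqrt{\sigma_a}\,e_{x_a}$ of a matrix $Y$. Put
$$\mathcal L=A^\#-iYY^T,\qquad G=\mathcal L^{-1},\qquad S=1+2iY^TGY .$$
There are two kinds of port. At a *cell port*, $A^\#$ has the reference diagonal entry $-4E$. At a *probe*, and everywhere else, $A^\#=A$.

A null vector of $\mathcal L$ vanishes at the ports, so it is a null vector of $A$. Hence $G$ exists almost surely, and the same holds in every subdomain. The identity $\operatorname{Im}G=G^*YY^TG$ shows that $S$ is unitary, and $S$ is symmetric. For real or vector-valued data $f$ define
$$\mathcal M_a(f)=\sum_j|S_{ja}|^2|f_j-f_a|^2,\qquad \mathcal Q(f)=\tfrac12\sum_a\mathcal M_a(f).$$
The coordinate data $f_a=x_a$ are denoted by $\mathbf x$.

*Closing* a cell port means removing it and restoring the true entry $-4E+\delta$. Fix a small $c_0$ and let $h(z)=\sqrt{z^2/c_0^2-1}-z/c_0$ be the branch that maps the upper half plane into the upper half disc. For $\sigma\ll c_0$ define the law of $\delta$ by
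$$\mathbb E\,(z-\delta)^{-1}=(z+\sigma h(z))^{-1}.\tag{1}$$
Its density on $[-c_0,c_0]$ is $\sigma\sqrt{1-\delta^2/c_0^2}\,\big/\,\pi[(1-2\sigma/c_0)\delta^2+\sigma^2]$.

For a port $a$ of strength $\sigma$ at the site $o$, write $G_{oo}=-1/(\Sigma+i\sigma)$ and $\mu_a=\min(1,|\Sigma|)$. The self-energy satisfies $\operatorname{Im}\Sigma\ge0$ and does not depend on $\sigma$.

**Lemma 2.** *If $\delta$ has the law (1) and is independent of the open system and of $f$, then*
$$\mathbb E_\delta\,\mathcal Q^{\rm closed}(f)\le\mathcal Q^{\rm open}(f)+C\mu_a\mathcal M_a(f).$$

*Proof.* Let $S_1$ be the block of $S$ on the other ports, and let $u=(S_{ja})_{j\ne a}$. If $\Sigma$ is real, then $u=0$ and nothing changes. Otherwise the closed matrix is $S_1+\gamma uu^T$, where
$$\gamma=\frac{i(\delta+i\sigma)(\Sigma+i\sigma)}{2\sigma(\Sigma-\delta)},\qquad \mathbb E\gamma=\frac i2\big(i-h(\Sigma)\big)\frac{\Sigma+i\sigma}{\Sigma+\sigma h(\Sigma)} .$$
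Since $|h(\Sigma)-i|\le C\mu_a$, we have $|\mathbb E\gamma|\le C\mu_a$.

It suffices to take scalar data with $f_a=0$. With $F=\operatorname{diag}f$, unitarity gives $\mathcal Q=\operatorname{tr}(F^2-FSFS^*)$. Therefore
$$\mathcal Q^{\rm closed}-\mathcal Q^{\rm open}=-2\operatorname{Re}(\gamma\,u^TFS_1^*Fu)-|\gamma|^2(u^*Fu)^2 .$$
Finally, $|u^TFS_1^*Fu|\le\|Fu\|^2=\mathcal M_a(f)$. ∎

We now construct bond configurations for which this error is small.

For some $q$, the block $\{1,\dots,q-1\}^2$ has an eigenvector $\phi$ of energy $E$, with non-zero bonds in the interior of the support. Indeed, the clean eigenvalues $2[\cos^2(\pi i/q)+\cos^2(\pi j/q)]^{1/2}$ are dense in $[0,2\sqrt2]$, and the bonds can be rescaled slightly. For $2\sqrt2<E<E_*$, interpolate between a clean block and a block of norm larger than $E$. A small perturbation and rescaling removes any zero bonds. We normalize $\max|\phi|=\phi(o)=1$.

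A *tile* is a square $[0,b)^2$ translated by $b\mathbb Z^2$, where $b$ is a large power of two. Its *cell* $\Lambda$ is the corresponding square $\{1,\dots,b-1\}^2$ without its four corners. Let $J$ be the set of sites of $\Lambda$ that have a neighbour outside. Let $J^+$ be $J$ together with its neighbours in $\Lambda$. Every site of $J$ has a neighbour in $\Lambda\setminus J$.

Draw horizontal and vertical *nodal lines* with spacing $q$ through the centre of the tile. Fill the blocks between them by successive reflections of the chosen block. Reflections in lattice lines preserve $t^0$, so these bond values are allowed. Let $k$ be the distance of a block from the central one in the maximum norm, counted in blocks.

Fix $\theta\in(0,1)$ with $1-\theta<W$. Bonds touching the nodal lines take their clean values, with one exception. Where a line separates blocks of indices $k$ and $k+1$, the bonds on the side of index $k$ are multiplied by $\theta$.

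Let $L\asymp b$ be the largest integer such that all blocks with $k\le L+2$ lie in $\Lambda\setminus J$. Extend $\phi$ by odd reflections, multiply it by $\theta^k$, and set it to zero on the nodal lines and for $k>L$. The resulting vector $\phi_0$ solves the eigenvalue equation except on the nodal contour around its support. There the error is $O(\theta^L)$. Put $\sigma=\theta^{2L}$.

The *exterior data* of $\Lambda$ consist of:

- all variables and marks that do not touch $\Lambda$;
- the products $\lambda_yt_{yy'}$ and the marks of the outgoing bonds $y\in J$, $y'\notin\Lambda$.

Call the tile *roomy* if these data are compatible with values $\lambda^0_y$, $y\in J$, for which all these sites and outgoing bonds have $|\omega_i|\le1-b^{-102}$. A tile fails to be roomy with probability at most $b^{-100}$. Put $\lambda^0=2$ off $J$, and let $A^0$ be the matrix formed from $\lambda^0$ and the bonds above. For each site $z$ put
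$$\tau_z=b^{-103}\min(1,\sigma\theta^{-2k(z)}),$$
where $k(z)$ is the index of a nearest block.

Given roomy exterior data, the *cell law* is defined as follows. The sites and inner bonds of $\Lambda$ are unmarked, and the entries of $A_\Lambda-A^0$ are independent. The diagonal entry at $o$ has the law (1). The other entries are uniform and centred, with these half-widths:

- $\min(\tau_y,\tau_z)$ on a bond $yz$;
- $\tau_z$ at a site $z$ of a block;
- $b^{-103}$ at a nodal site.

All the variables then stay at least $b^{-C}$ from the ends of their ranges. Hence the density of the cell law with respect to the true conditional law is at most $\exp(b^{C_0})$, for a constant $C_0$. On roomy data, the true conditional Lebesgue density of $A_\Lambda$ is at most $\exp(b^C)$.

**Lemma 3.** *Fix roomy exterior data and any ports outside $\Lambda$. For each exterior port $j$ there is $\alpha_j\ge0$, depending only on the exterior, with the following properties. For any entries and ports inside, and any port $a$ in $\Lambda\setminus J$,*
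$$|S_{ja}|^2\le C\alpha_j^2\sum_{y\in J^+}\sigma_a|G_{yx_a}|^2\le C\alpha_j^2\sum_{y\in J^+}\operatorname{Im}G_{yy}.\tag{2}$$
*Under the cell law, with a single cell port $a$ of strength $\sigma$ at $o$,*
$$\mathbb E\,\mu_a|S_{ja}|^2\le e^{-cb}\alpha_j^2,\qquad \mathbb E|S_{ja}|^2\ge e^{-C\log^2b}\alpha_j^2 .\tag{3}$$

*Proof.* Eliminating the exterior gives $G|_\Lambda=D^{-1}$ with $D=\mathcal L_\Lambda+\Xi$. The matrix $\Xi$ is symmetric, is supported on $J$, and has $\operatorname{Im}\Xi\le0$. Also $S_{ja}=2i\sqrt{\sigma_a}\,v(x_a)$, where $v=D^{-1}\zeta$ and $\zeta\in\mathbb C^J$ depends only on the exterior.

Put $\xi=(\Xi-i)^{-1}\zeta$ and $\alpha_j=\|\xi\|$. The matrix $D_1=\mathcal L_\Lambda+i1_J$ is bounded and nearest-neighbour. With $g=D^{-1}e_{x_a}$, the rows indexed by $J$ give
$$v(x_a)=-\xi^T(D_1g)_J,\qquad \xi=v_J+(\Xi-i)^{-1}(D_1v)_J .$$
The first identity proves (2). The second gives
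$$\alpha_j\le C\|v\|_{J^+}.\tag{4}$$

Let $\hat G$ be the Green function with the port strength $\sigma$ replaced by $\sqrt\sigma$. Then $\hat G_{yo}=G_{yo}(\Sigma+i\sigma)/(\Sigma+i\sqrt\sigma)$, so $|G_{yo}|\le2|\hat G_{yo}|$ when $|\Sigma|\ge\sqrt\sigma$. Otherwise $\mu_a\le\sqrt\sigma$. In both cases
$$\mu_a\sigma|G_{yo}|^2\le4\sqrt\sigma\,(\operatorname{Im}G_{yy}+\operatorname{Im}\hat G_{yy}).$$
Since $\int\operatorname{Im}G_{yy}\,dA_{yy}\le\pi$, and likewise for $\hat G$, the first bound in (3) follows.

For the second bound, note that each $G_{yy}$ and each $v(y)$ is a ratio of polynomials of degree at most two in any one entry. If that entry has half-width $\tau$, the logarithmic derivative exceeds $b^5/\tau$ with probability $O(b^{-5})$. There are $O(b^4)$ choices, so with probability at least $1/2$ this never happens. We work on that event. For $z\ne o$, with $\tau$ the half-width of $A_{zz}$ and $\tau'$ that of $A_{wy}$,
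$$|G_{yz}|^2\le\frac{b^5}\tau|G_{yy}|,\qquad |G_{yz}v(z)|\le\frac{b^5}\tau|v(y)|,\qquad |G_{ww}v(y)+G_{wy}v(w)|\le\frac{b^5}{\tau'}|v(w)|.\tag{5}$$

*The cell resonates.* By construction, $|(D\phi_0)(z)|\le b^C\sqrt{\sigma\tau_z}$ for $z\neq o$, and $|(D\phi_0)(o)|\le C\sigma$. So (5) gives
$$1=g^TD\phi_0\le C\sigma|G_{oo}|+b^C\sqrt{\sigma|G_{oo}|}.$$
Therefore $b^{-C}\le\sigma|G_{oo}|\le1$.

*The resonance reaches the outer blocks.* Call a quantity small if it is $O(b^C\sigma^{-1/2})$. By (5), $g$ is small on the nodal lines and $\tau_zg(z)$ is small everywhere. Hence $A^0g$ is small off $J$.

Take adjacent blocks of indices $k$ and $k'\in\{k,k+1\}$. On the second block, add to $g$ the reflection of $\theta^{k'-k}g$ from the first. The equation on the separating line shows that this sum is small on the adjoining column. It also satisfies the block equation up to small terms. Solving column by column, we find that it is small on the whole block.

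Iterating outwards gives $\max|g|\ge\theta^k|G_{oo}|-b^C\sigma^{-1/2}$ on each block of index $k\le L$. So each block of index $L-\lceil C'\log b\rceil$ contains a site $z$ with $|g(z)|\ge\sigma^{-1/2}$. By (5), $|v(z)|\le b^C\sqrt\sigma\,|v(o)|$ at that site.

*The remaining layers transmit.* From these blocks outwards, all half-widths are at least $b^{-C}$. For $w\notin J$ in this zone, the identity $\sum_yD_{wy}G_{yw}=1$ and the first bound of (5) give $|G_{ww}|\ge b^{-C}$. The same bound gives $|G_{wy}|\le b^C$ for $y\sim w$. The last bound of (5) now yields $|v(y)|\le b^C|v(w)|$.

Every site of $J^+$ is joined to one of the sites $z$ by $O(\log b)$ such steps. Thus $\|v\|_{J^+}\le e^{C\log^2b}\sqrt\sigma\,|v(o)|$, and (4) finishes the proof. ∎

Let us embed these cells in the true ensemble. Tiles of level $k$ have side $b_k$, where $b_{k+1}=b_k^2$ and $b_0$ is large. The domain $\mathcal D$ is any finite union of tiles of a top level $N$. Each tile of level $k\le N$ is *flagged* independently with probability $e^{-b_k}$. Using independent coins, each roomy tile is *accepted* with probability $\exp(-b_k^{C_0})$ times the density of the cell law.

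A tile is *active* if it is flagged and accepted, and all larger tiles containing it are roomy and unflagged. None of these choices alters the law of $A$.

Active tiles are disjoint, and no bond touches the cells of two disjoint tiles. The roominess of the ancestors of a tile is determined by its exterior data. Consequently, given that a tile is active, its cell has exactly the cell law. This remains so given its exterior data and the activity of all other tiles.

At *stage $n$*, every active tile of level at least $n$ carries its cell port. We also allow probes of a common strength $\eta$ at the soft sites of any deterministic set. An active cell contains no probe.

**Lemma 4.** *Let $n\le m\le N$. Starting from stage $n$, close all ports of levels below $m$ in some union of level-$m$ tiles, and denote the new energy by $\mathcal Q'$. There are numbers $\epsilon_n\to0$, depending only on $E$ and $W$, such that the following hold.*

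*(a) Let $f$ be deterministic and $\kappa$-Lipschitz. Suppose it is constant on each level-$m$ tile outside a union $\mathcal V$ of such tiles. Then*
$$\mathbb E\mathcal Q'(f)\le\mathbb E\mathcal Q(f)+\epsilon_n\big(\mathbb E\mathcal Q(f)+\kappa^2|\mathcal V|\big).$$

*(b) Let $\tilde f$ be a 2-Lipschitz function determined by the primed system. Close the remaining ports of levels below $m$, which gives stage $m$ with energy $\mathcal Q''$. Then*
$$\mathbb E\mathcal Q''(\tilde f)\le\mathbb E\mathcal Q'(\tilde f)+\epsilon_n\big(\mathbb E\mathcal Q'(\mathbf x)+|\mathcal D|\big).$$

*Proof.* We close the levels in increasing order. At level $k$, write $b=b_k$ and keep each port concerned open independently with probability $s$. Put
$$\Psi(s)=\mathbb E\mathcal Q(f)+\kappa^2|\mathcal V|,\qquad \mathcal E(s)=\sum_T\mathbb E\big[1_{T\text{ active}}\,\mathcal M_T(f)\big].$$
Here $\mathcal M_T$ is computed with the port of $T$ held open. Differentiation in $s$, Lemma 2 and (3) give $-\Psi'\le e^{-cb}\mathcal E$. Clearly $s\mathcal E\le2\Psi$.

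Near $s=0$ we use the parent $T'$ of $T$, with cell $\Lambda'$ and port site $o'$. We have
$$\mathcal M_T(f)\le2\sum_{j\notin\Lambda'}|S_{ja}|^2|f_j-f(o')|^2+2(\operatorname{osc}_{T'}f)^2 .$$
Condition on the system outside $\Lambda'$. If it permits $T$ to be active, it also permits $T'$ to be active, with probability at least $\exp(-b^C)$.

Apply (2) to $\Lambda'$, sum over the at most $\exp(b^C)$ arrangements of ports inside, and integrate over $A_{yy}$. This gives $\mathbb E[1_{T\text{ active}}|S_{ja}|^2]\le\exp(b^C)\alpha_j^2$. By the lower bound in (3), the first term is therefore at most $\exp(b^C)\,\mathbb E[1_{T'\text{ active}}\mathcal M_{T'}(f)]$ on average. Ports of level $k+1$ are still open here. The oscillation terms sum to at most $C\kappa^2|\mathcal V|$, because flags have probability $e^{-b}$. Hence
$$\mathcal E(s)\le\min\big(2/s,\exp(b^C)\big)\,\Psi(s).$$
The minimum has integral at most $b^{C'}$. Gronwall's inequality bounds the total error at this level by $e^{-c'b}\Psi(1)$. Summing over $k\ge n$ proves (a).

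In (b), $\tilde f$ is independent of the hidden values $\delta$ at the open ports, so Lemma 2 applies. Its errors obey $\mu_a\mathcal M_a(\tilde f)\le4\mu_a\mathcal M_a(\mathbf x)$, and the argument just given bounds their sum. ∎

We also need to know that the ports of a fixed stage absorb every wave within a finite distance.

**Lemma 5.** *Fix $n$ and let $N$ be large. The following hold uniformly in $N$, in $\mathcal D$ and in the set of probes.*

*(a) Suppose the cell ports in $z+(B_{2R}\setminus B_R)$ are those of stage $n$. Then the port $a$, if there is one, at any given site of $z+B_R$ satisfies*
$$\mathbb E\sum_{j\notin z+B_{2R}}|S_{ja}|^2\le C_nR^{-5}.$$

*(b) There is $d_n<\infty$ with the following property. Let $T$ be a level-$m$ tile, and let $m\to\infty$ and $\eta\to0$. At stage $n$,*
$$\frac1{2|T|}\,\mathbb E\sum_{a\in T}\mathcal M_a(\mathbf x)\to d_n .$$
*If we assume only that the cell ports in $T$ are those of stage $n$, then in probability*
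$$I_T:=\tfrac12\sum_{a,j\in T}|S_{ja}|^2|x_j-x_a|^2\ge(d_n-o(1))|T|.$$

*Proof. Observation.* Let $T$ have a large level $l$, and let $T^+$ be its union with the surrounding tiles of $\mathcal D$. Call $P\subset T^+$ dense if it meets every subtile of side $\ell=b_{l-2}=b_l^{1/4}$. We claim that, almost surely, $Au=0$ on $T^+$ and $u|_P=0$ imply $u|_T=0$.

Fix $z\in T$. Let $\mathcal B_k$ be the part of $\mathcal D$ within distance $k$ of $z$ in the maximum norm, and let $\partial_k=\mathcal B_k\setminus\mathcal B_{k-1}$. We work in $\mathcal B_{b_l}$. Let $Z$ be a smallest vertex set separating $P$ from $\partial=\partial_{b_l}$. Let $O$ be the set of sites joined to $\partial$ by paths avoiding $Z$.

Generically, the values of a solution on $\partial$ determine it, and its values on $Z$ determine it off $O$. By Menger's theorem there are $|Z|$ disjoint paths from $P$ to $\partial$. If all other bonds are set to zero, the map $u|_\partial\mapsto u|_P$ has rank $|Z|$. It therefore has this rank generically (compare Ref. [12]). Since it factors through $u|_Z$, the condition $u|_P=0$ forces $u=0$ off $O$.

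For $k<b_l$, replacing $Z\cap\mathcal B_{k-1}$ by $O\cap\partial_k$ gives another separator. Also, each subtile in $\mathcal B_{k-1}$ that meets $O$ meets $Z$. Hence
$$|O\cap\mathcal B_{k-1-\ell}|\le\ell^2|Z\cap\mathcal B_{k-1}|\le\ell^2|O\cap\partial_k| .$$
If $z\in O$, then $|O\cap\mathcal B_k|$ doubles whenever $k$ increases by $2\ell^2$. This is impossible for large $l$, which proves the claim.

By linear algebra, there is a constant $\kappa_l$ such that, except with probability $b_l^{-21}$,
$$\|u\|_T\le\kappa_l(\|Au\|_{T^+}+\|u\|_P)\quad\text{for all }u\text{ and all dense }P.\tag{6}$$

*Percolation.* Let $\pi_k$ be the probability that a level-$k$ tile contains no active level-$n$ tile, when levels above $k$ are ignored. Its interior children are independent of each other and of its flag and roominess. Thus $\pi_n<1$ and
$$1-\pi_{k+1}\ge(1-2b_{k+1}^{-100})\big(1-\pi_k^{(b_k-2)^2}\big).$$
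It follows that $\pi_k\le3b_k^{-100}$ for large $k$.

Call a level-$l$ tile bad if (6) fails, or if the level-$n$ ports are not dense in $T^+$ when levels above $l$ are ignored. Call a higher tile bad if it is flagged or not roomy. For large $l$, a tile of level $k\ge l$ is bad with probability at most $b_k^{-20}$. This event depends only on variables within distance $2b_k$. The *bad region* consists of the sites within distance $b_k$ of a bad tile of some level $k$.

We use a standard recursion [13]. Let $p(\rho)$ be the largest probability that the part of the bad region due to tiles of side at most $\rho/10$ crosses a translate of $B_{2\rho}\setminus B_\rho$. A crossing at scale $10\rho$ requires two distant crossings at scale $\rho$, or a bad tile of side comparable to $\rho$. Thus
$$p(10\rho)\le Cp(\rho)^2+C\rho^{-20}.$$
Since $p(\rho)=0$ for $\rho<10b_l$, we get $p(\rho)\le C\rho^{-20}$ once $l$ is fixed large enough. Except with probability $C_nR^{-9}$, all components of the bad region that meet $z+B_{2R}$ then have diameter at most $\sqrt R$.

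On that event, each subannulus of width $cR$ carries a function $\chi$ that rises from 0 to 1, has increments $O(R^{-1/2})$, and is constant on bad components. It is constructed as in Lemma 1(a).

*Absorption.* Let $u=Gy_a$. Away from $a$ and from the bad tiles, $\mathcal Lu=0$ and (6) give $\|u\|_T\le C_n\|Y^Tu\|_{T^+}$. Taking the imaginary part of $\langle\chi u,\mathcal Lu\rangle=0$, we obtain
$$\sum_j\chi(x_j)|y_j^Tu|^2\le C\sum_{x\sim y}|\chi_x-\chi_y||u_xu_y|\le C_nR^{-1/2}\sum_{j\text{ near the subannulus}}|y_j^Tu|^2 .$$
Ten separated subannuli give (a).

Suppose two systems agree on $z+B_{2R}$, and let $a,j\in z+B_R$. Green's identity gives $|S_{ja}-S'_{ja}|=2|(Gy_a)^T[A,\chi]G'y_j|$. On the same event this is at most $C_nR^{-1/2}$.

For (b), first keep only pairs with $|x_j-x_a|\le k$. Divide $T$ into subtiles of a large fixed level $l'$. Replace each by an isolated system with top level $l'$ and no probes. By the last estimate, and by continuity in $\eta$ in a finite system, the error in the truncated energy per site tends to zero in $L^1$ as $\eta\to0$ and then $l'\to\infty$.

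The isolated systems are independent and identically distributed. So the truncated energy per site converges in $L^1$ to a constant $d_{n,k}$. Truncated pairs that leave $T$ contribute $o(1)$. By (a), at stage $n$ the omitted pairs contribute at most $C_nk^{-3}$. Take $d_n=\lim_kd_{n,k}$. ∎

Lemma 4(a) gives $d_m\le d_n+\epsilon_n(d_n+1)$ for $m\ge n$. Hence $d=\lim d_n$ exists and is finite. It plays the role of the conductivity. The next step uses the vanishing capacity of a point in two dimensions.

**Lemma 6.** $d=0$.

*Proof.* Suppose $d>0$. Let $K$ be a large power of two and let $r=b_m$. Below, $o(1)$ refers to the limits $N\to\infty$, $m\to\infty$, $n\to\infty$, in this order and at fixed $K$.

Divide a level-$N$ tile into squares $z+B_{4K^2r}$. In each square let $T_z=z+[0,r)^2$. Starting from stage $n$ without probes, close the levels below $m$ in every hole $(z+B_{K^2r})\setminus T_z$.

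Call a square *regular* if all tiles of level at least $m$ that meet it are roomy and unflagged. This has probability $1-o(1)$, and the hole then contains no cell port.

*The first variation is small.* Let $\varphi_z$ be a $C$-Lipschitz function equal to $x-z$ on $T_z$ and zero outside $z+B_{2r}$. Let $V_z=\mathcal Q'(\mathbf x,\varphi_z)$ be the associated bilinear form. For small $\epsilon$ put $\tilde f=\mathbf x-\epsilon\sum_z\operatorname{sgn}(V_z)\varphi_z$. Then
$$\mathcal Q'(\tilde f)\le(1+C\epsilon^2)\mathcal Q'(\mathbf x)-2\epsilon\sum_z|V_z| .$$
By Lemmas 4(a) and 5, $\mathbb E\mathcal Q'(\mathbf x)\le(d+o(1))|\mathcal D|$.

At stage $m$ the density of ports is $O(e^{-r})$, while $|\tilde f-\mathbf x|\le Cr$. Hence $\mathbb E\mathcal Q''(\tilde f)=(d+o(1))|\mathcal D|$. Now apply Lemma 4(b). Since $\epsilon$ is arbitrary, the average of $\mathbb E|V_z|$ over $z$ is $o(r^2)$.

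Let $X=(x-z)1_{z+B_{4K^2r}}$ and $\Phi=X1_{T_z}$, regarded as diagonal matrices on the cell ports. Define
$$\tilde V_z(S)=\operatorname{tr}\Phi\cdot(X-S^{-1}XS).$$
On a regular square, $\tilde V_z$ differs from $V_z$ only through transmission from $T_z$ out of the square. By Lemma 5(a) and the Schwarz inequality, this difference is $o(r^2)$ on average. Thus, averaged over $z$,
$$\mathbb P\big(|\tilde V_z|\ge dr^2/32\big)=o(1).\tag{7}$$

*A nearly isolated ring.* Fix $z$. Add probes of strength $\eta=K/r$ at the soft sites of $z+(B_{2Kr}\setminus B_{Kr})$, with projection $M$. Let $\Gamma$ be the sum of $|S_{ja}|^2$ over probes $a$ and cell ports $j$.

Take data $f$ equal to 1 on this ring, equal to 0 on $z+B_{2r}$ and outside $z+B_{K^2r}$, and logarithmic in between. On a regular square, $\Gamma\le\mathcal Q'(f)$. Lemmas 5 and 4(a) give $\mathbb E\mathcal Q'(f)\le Cd/\log K+o(1)$.

We can therefore fix $K$ so that, with probability at least $3/4$, all of the following hold:

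- the square is regular;
- $\Gamma\le c_1\min(1,d)$, for a small constant $c_1$;
- $I:=I_{T_z}\ge dr^2/2$;
- the ring carries the function $\chi$ of Lemma 1(a).

We work on this event. Let $S_0$ be the block of $S$ on the cell ports. Let $S_1$ be its block on $T_z$, and $t$ its block from $T_z$ to the other cell ports. From $[G,\chi]=GM[\chi,A]MG$ we obtain the trace-norm bound
$$\|t\|_1\le C\Gamma/(\eta Kr)=C\Gamma/K^2 .$$
Since $\operatorname{tr}(1-S_0^*S_0)=\Gamma$, we also have $|\det S_0|^2\ge1-\Gamma$ and $\|S_0^{-1}-S_0^*\|_1\le C\Gamma$. Using $\|\Phi\|\le Cr$ and $\|X\|\le CK^2r$, we find
$$\tilde V_z(S_0)=\operatorname{tr}\Phi\cdot(\Phi-S_1^*\Phi S_1)+O(r^2\Gamma)=I+O(r^2\Gamma).$$
For small $c_1$ it follows that $|\det S_0\,\tilde V_z(S_0)|\ge I/4$.

*Analyticity.* Replace the probes by the potential $\zeta M$ with $\operatorname{Im}\zeta\le0$, and let $S(\zeta)$ be the scattering matrix on the cell ports. It is rational and contractive, it is unitary for real $\zeta$, and $S(-i\eta)=S_0$. The function $\det S(\zeta)\,\tilde V_z(S(\zeta))$ is a polynomial in its entries, so it is bounded and analytic.

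Let $\langle\cdot\rangle$ denote the average over $\zeta=\eta w$, with $w$ standard Cauchy. Subharmonicity gives
$$\langle|\tilde V_z|^{1/2}\rangle\ge\tfrac12I^{1/2}.$$
Moreover $\langle S\rangle=S_0$, so $\langle\|S-S_0\|_{HS}^2\rangle=\Gamma$. For real $\zeta$ we have $\tilde V_z=\sum_{a\in T_z,\,j}|S_{ja}|^2X_a\cdot(X_a-X_j)$. Hence
$$\langle|\tilde V_z|\rangle\le I+CK^2r^2\Gamma\le CK^2I .$$
By the Paley–Zygmund inequality, $|\tilde V_z|\ge I/16\ge dr^2/32$ on a set of Cauchy measure at least $cK^{-2}$. At least half of this measure lies in $|w|\le CK^2$.

*Return to the true ensemble.* Choose the cell ports as if the square were regular. This changes them only with probability $o(1)$, and the ports so chosen are unaffected by a shift on the ring. Apply Lemma 1(c) with $R=Kr$ and $s=K^2w$, and integrate over $|w|\le CK^2$. We obtain
$$\mathbb P\big(|\tilde V_z|\ge dr^2/32\big)\ge c(K)-o(1)$$
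for every $z$, with $c(K)>0$ independent of $n$, $m$ and $N$. This contradicts (7). ∎

Finally we turn the vanishing of $d$ into decay of the Green function.

*Proof of the Theorem. One annulus.* Let $R$ be a large power of 8, and write $Z_{i,j}=B_{jR}\setminus B_{iR}$. Let $M_{i,j}$ project onto the soft sites of $Z_{i,j}$. Define
$$\tilde{\mathcal L}=A_{Z_{3,16}}-\frac i{8R}(M_{3,4}+M_{8,16}),\qquad \beta_R=R^{-1}\|M_{8,16}\tilde{\mathcal L}^{-1}M_{3,4}\|_{HS}.$$
Choose $N$ with $b_N\le R<b_N^2$, so that $Z_{3,16}$ is a union of level-$N$ tiles. By Lemmas 4(a) and 5, the stage-$N$ system with these probes has
$$\mathbb E\mathcal Q(\mathbf x)\le CR^2\big(d_n+\epsilon_n+o(1)\big)$$
as $R\to\infty$, for every $n$.

Except with probability $CR^2e^{-\sqrt R}$, this system has no cell port, and then $\beta_R^2\le C\mathcal Q(\mathbf x)/R^2$. In any case $\beta_R^2\le CR^2$. Lemma 6 therefore gives $\mathbb E\beta_R^2\to0$.

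*Annuli in series.* Put
$$\mathcal L_R=A_{B_{2R}}-ie_0e_0^T-\frac iRM_{1,2},\qquad u=\mathcal L_R^{-1}e_0,\qquad a_R=R^{-1/2}\|M_{1,2}u\|\le1 .$$
The variables $a_R$ and $\beta_R$ are independent.

Let $\mathcal L(s)=\mathcal L_{8R}+sM_{1,4}/R$ for $|s|\le1$, and let $a_{8R}(s)$ be the corresponding amplitude. By Lemma 1(a), take $\chi$ falling to 0 in $Z_{1,2}$ and $\chi'$ rising to 1 in $Z_{3,4}$. Then
$$\mathcal L(s)\chi u=e_0+P_su,\qquad \tilde{\mathcal L}\chi'=\chi'\mathcal L(s)+P'_s,$$
where
$$P_s=[A,\chi]+\frac{i+s}RM_{1,2}\chi,\qquad P_s'=[A,\chi']-\frac{i/8+s}RM_{3,4}\chi' .$$
These operators are affine in $s$ and have norm at most $C/R$. They act within the ranges of $M_{1,2}$ and $M_{3,4}$ respectively. Combining the two identities gives
$$M_{8,16}\mathcal L(s)^{-1}e_0=-\big(M_{8,16}\tilde{\mathcal L}^{-1}P_s'\big)\,\mathcal L(s)^{-1}\,(P_su).$$
The outer factors have Hilbert–Schmidt norms at most $C\beta_R$ and $CR^{-1/2}a_R$. On the range of $M_{1,4}$, the middle factor has the form $R(D+s)^{-1}$ with $\operatorname{Im}D\le0$.

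Expanding the outer factors in $s$ and applying (A) gives $\int_{-1}^1a_{8R}(s)^{1/2}ds\le C(\beta_Ra_R)^{1/2}$. By Lemma 1(b),
$$\mathbb Ea_{8R}^{1/2}\le C\,\mathbb E\beta_R^{1/2}\;\mathbb Ea_R^{1/2}+O(R^{-\infty}).$$
Since $\mathbb E\beta_R^{1/2}\to0$, we conclude that
$$\mathbb Ea_R^{1/2}=O(R^{-\infty}).\tag{8}$$
The same holds around every site, because translations preserve the law of $H$ up to a sign gauge.

*The hypotheses of (B).* Multiplying $H_L$ by $(E'-\epsilon)/(E'+\epsilon)$ changes its law by at most $C\epsilon L^2$ in total variation. Apply this to the number of eigenvalues above $E'-\epsilon$, which is at most $L^2$. The expected number of eigenvalues within $\epsilon$ of $E'$ is then at most $C\epsilon L^4$. This is the first hypothesis.

Let $G=A_L^{-1}$. Let $x$ lie in the central third and $y$ on the boundary. Choose $R$ between $L/100$ and $L/10$, and centre the preceding construction at $x$. The matrix $G'=(A_L-ie_xe_x^T)^{-1}$ satisfies
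$$\|G'\|\le\|G\|+\|G\|^2,\qquad G'_{yx}=-e_y^TG'P_0u,\qquad G_{yx}=(1-iG_{xx})G'_{yx}.$$
So $|G_{yx}|\le C(1+\|G\|)^3a_R$.

By the first hypothesis, Lemma 1(a) and (8), the following hold with probability tending to one: $\|G\|\le L^5$, the cutoffs exist, and $a_R\le L^{-30}$ for every $x$. Since $(H_L-E)^{-1}=\lambda G\lambda$, the second hypothesis follows.

Thus (B) applies near every energy with $0<|E|<E_*$. Countably many such neighbourhoods cover this set, and finitely many cover any compact $I$. The remaining points $0$ and $\pm E_*$ carry no continuous spectrum. ∎

To summarize, the π-flux model with random hopping has a complete set of square-summable eigenstates for every $W>0$. Those at non-zero energies inside the band are exponentially localized. There is no critical phase of finite width around the Dirac point, so the critical behaviour seen there in Ref. [3] is a finite-size effect, as its authors suggested. The proof uses $E\ne0$ to obtain diagonal randomness, time-reversal symmetry in Lemma 2, and two dimensions in Lemma 6. It gives no useful estimate of the localization length as $E\to0$, and it does not determine the density of states or the level statistics near the band centre.
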